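\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\cC{\mathcal C}
\def\cH{\mathcal H}
\def\PG{\mathrm{PG}}
\def\Q{\mathrm{Q}}
\def\Fq{\mathbb{F}_q}

\title{Bounding caps and partial ovoids by counting secants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a cap in $\PG(r,q)$, $r\geq 4$, has at most $\frac12q^{r-1}+O(q^{r-2})$ points, and that the number of caps is at most $2^{(1/2+o(1))q^{r-1}}$. In both cases, the earlier bounds valid for all $q$ have leading constant $1$. We also show that a partial ovoid of the elliptic quadric $\Q^-(2r+1,q)$, $r\geq3$, has $O(q^{r+1-1/500})$ points. This improves the Delsarte--Hoffman bound by a power of $q$ that does not depend on the characteristic.
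\end{abstract}

\section{Introduction}

One of the oldest questions in finite geometry asks for the size $m_2(r,q)$ of the largest \emph{cap} in $\PG(r,q)$, that is, the largest point set without a collinear triple. Equivalently, it asks for the greatest length of a linear code with redundancy $r+1$ and minimum distance at least $4$. Looking at the lines through one point of the cap gives $m_2(r,q)\leq(1+o(1))q^{r-1}$, and conics and elliptic quadrics show that this is asymptotically correct for $r=2,3$. For $r=4$ the largest known caps have order $q^2$, whereas the general upper bounds in the survey of Hirschfeld and Thas \cite{HT} improve the elementary one only in terms of lower order.

\begin{theorem}[\cite{Hirschfeld,Thas}, see \cite{HT}]
If $q\geq197$ is odd, then $m_2(4,q)<q^3-\frac14q^{5/2}+2q^2$. If $q\geq 2048$ is even, then $m_2(4,q)<q^3-2q^2+O(q^{3/2})$.
\end{theorem}

For prime $q$, Voloch's theorem on arcs \cite{Voloch}, combined with \cite{NS,STV}, lowers the leading constant to about $0.98$. The polynomial method of Ellenberg and Gijswijt \cite{EG} is much stronger when $r$ is large in terms of the characteristic, but it gives nothing for $r=4$, nor for fixed $r$ and large prime $q$.

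The same quantity $q^{r-1}$ governs the problem of \emph{counting} caps. Mattheus and Van de Voorde \cite{MV} used the container method to bound the number of caps, partial ovoids and related substructures; see also Nenadov \cite{Nenadov}. Their containers have roughly the size of the elementary bound in the case of caps, and of the Delsarte--Hoffman bound in the case of partial ovoids. The resulting counts are asymptotically sharp when these bounds are attained. As they point out, this is known to happen only in small dimension.

In this paper we improve both bounds. For caps, we halve the leading constant in every dimension $r\geq4$ and for all $q$, and we halve the exponent in the number of caps as well. We do not decide whether $m_2(4,q)=o(q^3)$.

For partial ovoids of $\Q^-(2r+1,q)$ we lower the order of magnitude. Here the Delsarte--Hoffman bound is $q^{r+1}+1$, and De Beule, Klein, Metsch and Storme \cite{DKMS} reduced it to $(\frac12+o(1))q^{r+1}$. The $p$-rank bound of Blokhuis and Moorhouse \cite{BM} (see also \cite{ISX}) saves a power of $q$ when the characteristic $p$ is small in terms of $r$; for $r=3$ this means $p\leq11$. To our knowledge, no power saving was known for large prime $q$ in any fixed rank.

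Both proofs study the number of secants through a point, whose Fourier transform is a square and hence non-negative. That a cap forces large negative Fourier coefficients is the starting point of Meshulam's argument \cite{Meshulam}. The positivity that we add is a form of the Krein condition. Ihringer \cite{Ihringer} applied approximate Krein conditions to caps whose secants are almost evenly distributed; we make no such assumption. For partial ovoids we also count additive relations among large Fourier coefficients, as Bateman and Katz \cite{BK} do, and partial symmetries of a point set, in the spirit of Elekes and Sharir \cite{ES}.

\paragraph{Organisation of the paper and main results}
Section \ref{sec:method} collects the facts on {\bf eigenvalues and secants} that we need. In Section \ref{sec:caps} we apply them to {\bf caps} in $\PG(r,q)$, $r\geq4$, and prove that
\begin{itemize}
\item every cap has at most $\frac12q^{r-1}+O(q^{r-2})$ points (Corollary \ref{cor:caps});
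\item there are at most $2^{(1/2+o(1))q^{r-1}}$ caps (Theorem \ref{thm:count}).
\end{itemize}
In Section \ref{sec:ovoids} we turn to {\bf partial ovoids} and prove that
\begin{itemize}
\item every partial ovoid of $\Q^-(2r+1,q)$, $r\geq3$, has $O(q^{r+1-1/500})$ points (Theorem \ref{thm:ovoids}).
\end{itemize}

\section{Eigenvalues and secants}\label{sec:method}

Let $V=\Fq^n$, let $B$ be a non-degenerate symmetric bilinear form on $V$, and let $\psi$ be a non-trivial additive character of $\Fq$. The Fourier transform of a function $f$ on $V$ is $\widehat f(\xi)=\sum_x f(x)\psi(B(x,\xi))$. All our functions will be real and invariant under multiplication of the argument by non-zero scalars. The transform of such a function is of the same kind, and transforming twice gives $q^nf$. By orthogonality of characters,
\begin{equation}\label{eq:moments}
\sum_\xi\widehat f(\xi)^j=q^n\sum_{x_1+\dots+x_j=0}f(x_1)\cdots f(x_j),
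\end{equation}
which for $j=2$ is Parseval's identity. If $f(0)=0$, then summing over one projective point at a time gives
\begin{equation}\label{eq:radon}
(q-1)\widehat f(\xi)=q\sum_{x\in\xi^\perp}f(x)-\sum_{x\in V}f(x).
\end{equation}

\noindent\textbf{Notation.} Let $S$ be a set of $k\geq1$ points of $\PG(n-1,q)$. Let $A$ be the set of non-zero vectors that span a point of $S$, and put $a=|A|=(q-1)k$. We write
\[\lambda=\widehat{1_A},\qquad \rho(z)=|\{(x,y)\in A^2:x+y=z\}|.\]
The numbers $\lambda(\xi)$ are the eigenvalues of the Cayley graph on $V$ generated by $A$. We let $t$ be the number of unordered collinear triples in $S$, and for $z\neq0$ we let $t(z)$ be the number of these triples whose line passes through $\langle z\rangle$. Thus $\sum_{z\neq0}t(z)=(q^2-1)t$. Finally, $X\lesssim Y$ and $X=O(Y)$ refer to absolute constants, and $o(1)$ refers to $q\to\infty$.

\begin{lemma}\label{lem:basic}
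The following statements hold.
\begin{enumerate}
\item $\lambda(0)=\rho(0)=a$, and $\lambda(\xi)=q|S\cap\xi^\perp|-k\geq-k$ for $\xi\neq0$.
\item $\widehat\rho=\lambda^2$, $\widehat{\lambda^2}=q^n\rho$ and $\sum_\xi\lambda(\xi)^2=q^na$.
\item $\sum_\xi\lambda(\xi)^3=q^na(q-2+6t/k)$.
\item $\rho(z)\leq q+3t(z)$ for $z\in A$, and $\rho(z)\leq k+3t(z)$ for $z\notin A\cup\{0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from \eqref{eq:radon}, and the second holds because $\rho$ is the convolution of $1_A$ with itself. Three vectors of $A$ with sum zero span either a single point or three distinct collinear points. There are $a(q-2)$ ordered triples of the first kind and $6t(q-1)$ of the second, so the third item follows from \eqref{eq:moments}.

For the last item, let $\ell$ run over the lines through $\langle z\rangle$ and put $j_\ell=|\ell\cap S|$, so that $t(z)=\sum_\ell\binom{j_\ell}{3}$. If $z\in A$, then $\rho(z)=q-2+\sum_\ell(j_\ell-1)(j_\ell-2)$, and $(j-1)(j-2)\leq3\binom j3$ for $j\geq1$. If $z\notin A$, then $\rho(z)=\sum_\ell j_\ell(j_\ell-1)$, and we use $j(j-1)\leq j+3\binom j3$ together with $\sum_\ell j_\ell=k$.
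\end{proof}

The mean value of $\rho$ is $d:=a^2/q^n$. The next lemma says that this mean cannot decrease when it is weighted by the square of a positive definite function.

\begin{lemma}\label{lem:krein}
If $w\geq0$ and $g=\widehat w$, then
\[\sum_z\rho(z)g(z)^2\geq d\sum_zg(z)^2.\]
\end{lemma}

\begin{proof}
Expanding $g$ and using $\widehat\rho=\lambda^2$, the left-hand side becomes $\sum_{\xi,\eta}w(\xi)w(\eta)\lambda(\xi+\eta)^2$. Every term is non-negative. Those with $\eta=-\xi$ add up to $a^2\sum_\xi w(\xi)^2$, which is the right-hand side by Parseval's identity.
\end{proof}

\section{The secant method for caps}\label{sec:caps}

For a cap, $\rho$ is negligible on $A$ and at most $k$ on the other non-zero vectors. We will construct a weight $g^2$ as in Lemma \ref{lem:krein} that puts a proportion of at least about $d/k$ of its mass on $A$. Up to error terms, the lemma then reads $d\leq k(1-d/k)$, that is, $2d\leq k$. Since $d$ is about $k^2/q^{r-1}$, this is the bound we want. With the counting application in mind, we allow some collinear triples.

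\begin{theorem}\label{thm:robust}
Let $r\geq4$, and let $S$ be a set of $k$ points of $\PG(r,q)$ with at most $q^{1/3}k$ collinear triples. Then
\[k\leq\tfrac12q^{r-1}+O(q^{r-2}).\]
\end{theorem}

\begin{proof}
Put $n=r+1$. Since $k\leq2q^r$, we may assume that $q\geq16$. We may also assume that $k\geq\frac12q^{n-2}$. Then $d\geq k/8\geq q^3/16\geq14q$.

\medskip
\textbf{The weight.} Let $w(\xi)=\lambda(\xi)^2$ if $\lambda(\xi)<0$, and $w(\xi)=0$ otherwise. Put $g=\widehat w$ and
\[M=\sum_{\lambda(\xi)<0}|\lambda(\xi)|^3,\qquad E=\sum_{z\in V}g(z)^2,\qquad E_A=\sum_{z\in A}g(z)^2.\]
By Lemma \ref{lem:basic}(3) we have $a^3-M\leq\sum_\xi\lambda(\xi)^3\leq7q^{n+1}a$, and hence
\[M\geq q^na(d-7q)\geq a^3/2.\]
A negative eigenvalue has absolute value at most $k$, so Parseval's identity gives $E=q^n\sum_\xi w(\xi)^2\leq q^nkM$. On the other hand, $\sum_{z\in A}g(z)=\sum_\xi w(\xi)\lambda(\xi)=-M$, so $E_A\geq M^2/a$ by the Cauchy--Schwarz inequality. It follows that
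\begin{equation}\label{eq:mass}
\frac{E_A}{E}\geq\frac{M}{q^nak}\geq\frac{d-7q}{k}\qquad\text{and}\qquad E\geq\frac{a^5}{4}\gtrsim q^5k^5.
\end{equation}

\textbf{The error terms.} Lemma \ref{lem:basic}(2) shows that $0\leq g(0)\leq q^na$. Now let $z\neq0$. By \eqref{eq:radon} we have $g(z)\geq-g(0)/(q-1)\geq-q^nk$, and also
\[g(z)\leq\sum_{\xi\in z^\perp}w(\xi)\leq\sum_{\xi\in z^\perp}\lambda(\xi)^2=\frac1q\sum_{s\in\Fq}\widehat{\lambda^2}(sz)=q^{n-1}\bigl(a+(q-1)\rho(z)\bigr)\leq q^n(k+\rho(z)).\]
As $\rho(z)\leq k+3t\leq4q^{1/3}k$, we get $|g(z)|\leq5q^{n+1/3}k$. Therefore
\[R:=\rho(0)g(0)^2+3\sum_{z\neq0}t(z)g(z)^2\leq q^{2n}a^3+75\,q^2t\,q^{2n+2/3}k^2\leq76\,q^{2n+3}k^3.\]
Together with \eqref{eq:mass}, this gives $R/E\lesssim q^{2n-2}/k^2\lesssim q^2$.

\medskip
\textbf{Conclusion.} By Lemma \ref{lem:krein} and Lemma \ref{lem:basic}(4),
\[dE\leq\sum_z\rho(z)g(z)^2\leq k(E-E_A)+qE_A+R.\]
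Dividing by $E$ and using \eqref{eq:mass}, we obtain $d\leq k-(d-7q)+q+O(q^2)$, that is, $2d\leq k+O(q^2)$. Dividing by $k\geq q^3/2$ gives
\[2\left(1-\frac1q\right)^2\frac{k}{q^{r-1}}\leq1+O\left(\frac1q\right),\]
and the theorem follows.
\end{proof}

\subsection{First application: the size of a cap}

A cap has no collinear triples at all, so Theorem \ref{thm:robust} applies directly.

\begin{cor}\label{cor:caps}
There is an absolute constant $C$ such that for all $r\geq4$ and all prime powers $q$,
\[m_2(r,q)\leq\tfrac12q^{r-1}+Cq^{r-2}.\]
\end{cor}

\begin{remark}
We comment on the range of $r$ and on the constant.
\begin{enumerate}
\item The statement is false for $r=3$. In that case the error term in $2d\leq k+O(q^2)$ is as large as $k$.
\item The constant $\frac12$ also occurs in a natural example. View the conics of $\PG(2,q)$ as the points of $\PG(5,q)$, and let $S$ consist of the $(q^4-q)/2$ pairs of conjugate lines over $\mathbb F_{q^2}$. If two such pairs have different singular points, then the third singular conic in their pencil consists of two lines over $\Fq$. So every collinear triple of $S$ lies in one of the $q^2+q+1$ planes of conics with a prescribed singular point. Hence $S$ has $O(q^7)$ collinear triples, against order $q^8$ for a random set of the same size. This suggests that going below $\frac12$ for $r\leq5$ requires a finer count of triples than ours.
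\end{enumerate}
\end{remark}

\subsection{Second application: the number of caps}

Corollary \ref{cor:caps} alone does not lower the exponent in the number of caps, because a set of $q^{r-1}$ points has $2^{(1-o(1))q^{r-1}}$ subsets of half its size. We need smaller containers. We start from the following ones.

\begin{theorem}[{\cite[Corollary 3.5 and Theorem 3.6]{MV}}]\label{thm:MV}
Let $r\geq3$ and let $q$ be sufficiently large. There is a family $\cC$ of point sets of $\PG(r,q)$, each of size at most $4(q^r-1)/(q-1)$, such that every cap lies in a member of $\cC$ and $\ln|\cC|=O(q^{(r-1)/2}\ln^2q)$.
\end{theorem}

We shrink them with the container theorem of Saxton and Thomason. For a hypergraph $\cH$, we write $e(\cH)$ for its number of edges, $\Delta_1(\cH)$ for its maximum degree, and $\Delta_2(\cH)$ for the largest number of edges through a pair of vertices.

\begin{theorem}[{\cite{ST}, see \cite[Theorem 3.8]{MV}}]\label{thm:ST}
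There are constants $c,c_0>0$ with the following property. Let $\cH$ be a $3$-uniform hypergraph with $N$ vertices and average degree $\delta$, and let $0<\tau<1/2$ satisfy $\Delta_2(\cH)\leq c\tau\delta$ and $1\leq c\tau^2\delta$. Then there is a family of at most $\exp(c_0\tau N\ln(1/\tau))$ vertex sets, each spanning at most $e(\cH)/2$ edges, such that every independent set lies in one of them.
\end{theorem}

To apply it, we turn Theorem \ref{thm:robust} into a balanced supersaturation statement, in the sense of Morris and Saxton \cite{MS}.

\begin{lemma}\label{lem:supersat}
Let $r\geq4$ and $\varepsilon>0$, let $q$ be sufficiently large, and put $D=\lfloor q^{1/7}\rfloor$. On every set $U$ of at least $(\frac12+\varepsilon)q^{r-1}$ points of $\PG(r,q)$ there is a hypergraph $\cH$ of collinear triples with
\[\Delta_1(\cH)\leq D,\qquad\Delta_2(\cH)\leq1,\qquad e(\cH)\geq\varepsilon Dq^{r-1}/6.\]
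\end{lemma}

\begin{proof}
Take $\cH$ maximal subject to the first two conditions, and let $S\subseteq U$ be the set of points of degree less than $D$. Call a pair of points \emph{covered} if it lies in an edge of $\cH$. Every point is in at most $2D$ covered pairs. By maximality, every collinear triple of $S$ contains a covered pair.

Among any $4D+3$ points we can greedily pick three without a covered pair, so every line has at most $4D+2$ points of $S$. There are at most $D|S|$ covered pairs inside $S$, and hence at most $4D^2|S|\leq q^{1/3}|S|$ collinear triples in $S$. Theorem \ref{thm:robust} gives $|S|\leq(\frac12+\frac\varepsilon2)q^{r-1}$. So at least $\varepsilon q^{r-1}/2$ points have degree $D$, which gives the bound on $e(\cH)$.
\end{proof}

\begin{theorem}\label{thm:count}
For fixed $r\geq4$, the number of caps in $\PG(r,q)$ is at most $2^{(1/2+o(1))q^{r-1}}$.
\end{theorem}

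\begin{proof}
Fix $\varepsilon>0$ and let $q$ be large. The containers of Theorem \ref{thm:MV} have at most $5q^{r-1}$ points. Let $U$ be a container with at least $(\frac12+\varepsilon)q^{r-1}$ points, and take $\cH$ from Lemma \ref{lem:supersat}. Its average degree is at least $\varepsilon D/10$, so Theorem \ref{thm:ST} applies with $\tau=D^{-1/3}$. Every cap in $U$ is independent in $\cH$. We can thus replace $U$ by $\exp(o(q^{r-1}))$ subsets, each of which omits at least
\[\frac{e(\cH)}{2\Delta_1(\cH)}\geq\frac{\varepsilon q^{r-1}}{12}\]
points of $U$. We do this for every such $U$ and repeat. After at most $60/\varepsilon$ rounds we have $\exp(o(q^{r-1}))$ containers, all with fewer than $(\frac12+\varepsilon)q^{r-1}$ points. Hence there are at most $2^{(1/2+\varepsilon+o(1))q^{r-1}}$ caps, and $\varepsilon$ was arbitrary.
\end{proof}

\section{The secant method for partial ovoids}\label{sec:ovoids}

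A \emph{partial ovoid} of a quadric is a set of its points, no two of which lie on a line of the quadric. We will use the standard fact that partial ovoids of $\Q^-(5,q)$ and of $\Q(6,q)$ have at most $q^3+1$ points; see for instance \cite[Corollary 2.6]{MV}.

The main case is $\Q^-(7,q)$. On a quadric, the secants through a fixed external point come from a reflection. We will show that a large partial ovoid is partially preserved by many reflections, and hence by very many products of four reflections. Isometries preserve an invariant of quadruples of points, and this leaves no room for so many of them.

\medskip
\noindent\textbf{Notation.} Let $Q$ be an elliptic quadratic form on $V=\Fq^8$ and let $B(x,y)=Q(x+y)-Q(x)-Q(y)$. This form is non-degenerate in every characteristic. For a vector $p$ with $Q(p)\neq0$, the \emph{reflection}
\[\sigma_p(x)=x-\frac{B(x,p)}{Q(p)}\,p\]
is an isometry of order two. It determines, and depends only on, the point $\langle p\rangle$.

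Until the end of the proof of Proposition \ref{prop:rank3}, we suppose that $q$ is sufficiently large and that $S$ is a partial ovoid of $\Q^-(7,q)$ of size
\begin{equation}\label{eq:assume}
k=q^4/K,\qquad\text{where}\quad1\leq K\leq q^{1/500}.
\end{equation}
Thus $B(x,y)\neq0$ whenever $\langle x\rangle$ and $\langle y\rangle$ are distinct points of $S$. We define $A$, $a$, $\lambda$ and $\rho$ as in Section \ref{sec:method}.

\subsection{Reflections with large overlap}

\begin{lemma}\label{lem:ovoidbasic}
The following statements hold.
\begin{enumerate}
\item Every hyperplane contains at most $q^3+1$ points of $S$.
\item For $z\neq0$ we have $\rho(z)\leq k$ and $|\lambda(z)|\leq q^4$. For $z\in A$ we have $\lambda(z)=q-k$.
\item If $Q(p)=0$ and $p\notin A\cup\{0\}$, then $\rho(p)=0$. If $Q(p)\neq0$, then $\rho(p)\leq|S\cap\sigma_pS|$.
\end{enumerate}
\end{lemma}

\begin{proof}
A hyperplane meets the quadric in a $\Q(6,q)$ or in a cone over a $\Q^-(5,q)$. In the second case, either the vertex is the only point of $S$ in the hyperplane, or the points of $S$ in the hyperplane project injectively from the vertex to a partial ovoid of $\Q^-(5,q)$. This proves the first item.

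A line with three points of the quadric lies on it, so $S$ is a cap. Also $S\cap z^\perp=\{\langle z\rangle\}$ for $z\in A$. The second item now follows from the first and Lemma \ref{lem:basic}, since $q\leq k\leq q^4$.

Finally, let $p=x+y$ with $x,y\in A$. Then $Q(p)=B(x,y)=B(x,p)$. If $Q(p)=0$, then $\langle x\rangle=\langle y\rangle$, so $p\in A\cup\{0\}$. If $Q(p)\neq0$, then $\sigma_p(x)=-y$, so $\langle x\rangle\in S\cap\sigma_pS$. Moreover, the equation $B(x,p)=Q(p)$ determines $x$ from $\langle x\rangle$.
\end{proof}

\begin{lemma}\label{lem:P}
There is a set $P$ of points off the quadric such that $|P|\gtrsim q^4K^{-6}$ and, for all $\langle p\rangle\in P$,
\[\rho(p)\gtrsim kK^{-5}\qquad\text{and}\qquad\lambda(p)\gtrsim q^4K^{-5}.\]
\end{lemma}

\begin{proof}
By \eqref{eq:moments}, the number of $(x,y,z)\in A^3$ with $x+y+z\in A$ is $q^{-8}\sum_\xi\lambda(\xi)^4\geq q^{-8}a(k-q)^4$. Since $\widehat\rho=\lambda^2$, it follows that
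\[\sum_p\rho(p)\lambda(p)^3=\sum_{x,y,z\in A}\lambda(x+y+z)^2\geq q^{-8}a(k-q)^6\geq\tfrac34q^{21}K^{-7}.\]
The term $p=0$ equals $a^4\leq q^{20}\leq\frac14q^{21}K^{-7}$. By Lemma \ref{lem:ovoidbasic}, no other term with $Q(p)=0$ is positive. As $\sum_p\lambda(p)^2\leq q^{13}/K$, the terms with $\rho(p)\lambda(p)\leq\frac14q^8K^{-6}$ contribute at most $\frac14q^{21}K^{-7}$.

Let $P$ be the set of points $\langle p\rangle$ with $Q(p)\neq0$ and $\rho(p)\lambda(p)>\frac14q^8K^{-6}$. The vectors spanning these points contribute at least $\frac14q^{21}K^{-7}$ to the sum, and each point contributes at most $q\cdot k\cdot q^{12}=q^{17}/K$. This gives the bound on $|P|$. The other two bounds follow from $\lambda(p)\leq q^4$ and $\rho(p)\leq k$.
\end{proof}

To see that products of these reflections are mostly distinct, we need to know that a few points of $P$ rarely span many more. This is the step that requires dimension $8$.

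\begin{lemma}\label{lem:span}
For $1\leq i\leq4$ we have
\[\sum|P\cap\langle p_1,\dots,p_i\rangle|\lesssim K^{74}|P|^i,\]
where the sum is over all ordered $i$-tuples of linearly independent points of $P$.
\end{lemma}

\begin{proof}
By Parseval's identity and Lemma \ref{lem:ovoidbasic}(2),
\[\sum_z\rho(z)^2=q^{-8}\sum_\xi\lambda(\xi)^4\leq q^{-8}(a^4+q^8\cdot q^8a)\lesssim q^{13}.\]
Hence for $3\leq j\leq5$ we have $\sum_z\rho(z)^j\leq a^j+k^{j-2}\sum_z\rho(z)^2\lesssim q^{4j+5}$. Applying \eqref{eq:moments} to $f=\lambda^2$, we find
\[\sum_{v_1+\dots+v_j=0}\lambda(v_1)^2\cdots\lambda(v_j)^2=q^{8j-8}\sum_z\rho(z)^j\lesssim q^{12j-3}.\]
Let $Z_j$ be the number of $j$-tuples of vectors that span points of $P$ and have sum zero. Each such tuple contributes $\gtrsim q^{8j}K^{-10j}$ to the left-hand side, so $Z_j\lesssim K^{10j}q^{4j-3}$.

A point of $P\cap\langle p_1,\dots,p_i\rangle$ is a combination, with non-zero coefficients, of some $s$ of the vectors $p_1,\dots,p_i$. The points with $s=1$ contribute at most $4|P|^i$ to the sum in the lemma. For $2\leq s\leq i$, the $s+1$ points involved give $q-1$ tuples counted by $Z_{s+1}$. Their contribution is therefore at most
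\[\binom is|P|^{i-s}\frac{Z_{s+1}}{q-1}\lesssim|P|^{i-s}K^{10s+10}q^{4s}\lesssim K^{16s+10}|P|^i,\]
where we used $q^4\lesssim K^6|P|$. Since $s\leq4$, the lemma follows.
\end{proof}

\subsection{Products of four reflections}

For an isometry $h$ of $V$, we write $S_h=\{X\in S:hX\in S\}$.

\begin{lemma}\label{lem:G}
There is a set $G$ of isometries with $|G|\gtrsim q^{16}K^{-326}$ such that, for every $h\in G$,
\begin{enumerate}
\item $|S_h|\gtrsim q^4K^{-21}$;
\item the image $W$ of $h-1$ has dimension $4$, and the kernel of $h-1$ is $W^\perp$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:ovoidbasic}(3) and \ref{lem:P}, there is a number $\theta\gtrsim K^{-5}$ such that $|S\cap\sigma_pS|\geq\theta k$ for all $\langle p\rangle\in P$. For $X,Y\in S$, let $T_{XY}$ be the proportion of $\langle p\rangle\in P$ with $\sigma_pX=Y$. The matrix $T$ is symmetric, and the all-ones vector $\mathbf1$ satisfies $\mathbf1^\top T\mathbf1\geq\theta k$. Two applications of the Cauchy--Schwarz inequality give
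\[\mathbf1^\top T^4\mathbf1\geq\frac{(\mathbf1^\top T^2\mathbf1)^2}{k}\geq\frac{(\mathbf1^\top T\mathbf1)^4}{k^3}\geq\theta^4k.\]
Choose $\langle p_1\rangle,\dots,\langle p_4\rangle\in P$ independently and uniformly at random, and put $h=\sigma_{p_4}\sigma_{p_3}\sigma_{p_2}\sigma_{p_1}$ and $W=\langle p_1,\dots,p_4\rangle$. The expectation of $|S_h|$ is at least $\mathbf1^\top T^4\mathbf1$. Since $|S_h|\leq k$, we have $|S_h|\geq\theta^4k/2$ with probability at least $\theta^4/2$.

If $p_1,\dots,p_4$ are linearly dependent, then some $p_{i+1}$ lies in the span of linearly independent $p_1,\dots,p_i$. By Lemma \ref{lem:span}, this has probability $O(K^{74}/|P|)=o(\theta^4)$. Put $L=c_1K^{94}$, with $c_1$ a sufficiently large constant. By Lemma \ref{lem:span} and Markov's inequality, the probability that $\dim W=4$ and $|P\cap W|>L$ is at most $\theta^4/8$. Hence at least $\theta^4|P|^4/4$ quadruples satisfy
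\[|S_h|\geq\theta^4k/2,\qquad\dim W=4,\qquad|P\cap W|\leq L.\]
Call these quadruples \emph{good}, and let $G$ be the set of their products $h$. The first item is then clear.

For the second, let $x_0\in V$ and write $x_i=\sigma_{p_i}(x_{i-1})=x_{i-1}-b_ip_i$. Then $hx_0-x_0=-\sum_ib_ip_i\in W$. As the $p_i$ are independent, this vanishes exactly when all $b_i$ are zero, that is, when $x_0\in W^\perp$. So the kernel of $h-1$ is $W^\perp$, and its image is $W$ by a dimension count.

In particular, $h$ determines $W$. Moreover, $h$ and the first three points of a quadruple determine the fourth. So each $h\in G$ comes from at most $L^3$ good quadruples, and
\[|G|\geq\frac{\theta^4|P|^4}{4L^3}\gtrsim q^{16}K^{-20-24-282}.\qedhere\]
\end{proof}

\begin{prop}\label{prop:rank3}
For sufficiently large $q$, every partial ovoid of $\Q^-(7,q)$ has fewer than $q^{4-1/500}$ points.
\end{prop}

\begin{proof}
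Otherwise, passing to a subset gives a partial ovoid $S$ that satisfies \eqref{eq:assume}. Fix a spanning vector for each point of $S$, and take $G$ from Lemma \ref{lem:G}. Let $N$ be the number of tuples $(h,\langle x_1\rangle,\dots,\langle x_4\rangle)$ such that $h\in G$, all $\langle x_i\rangle$ lie in $S_h$, and the four vectors $hx_i-x_i$ are linearly independent.

\medskip
\textbf{Lower bound for $N$.} Fix $h$ and choose the points one by one. Since $h-1$ has rank $4$, the forbidden choices at each step lie in a proper subspace of $V$. By Lemma \ref{lem:ovoidbasic}(1), there are at most $q^3+1\leq|S_h|/2$ of them. Hence
\[N\geq\sum_{h\in G}(|S_h|/2)^4\gtrsim q^{32}K^{-410}.\]

\textbf{Upper bound for $N$.} Write $hx_i=s_iy_i$, where $y_i$ is the fixed vector of a point of $S$ and $s_i\in\Fq^*$. The points $\langle x_i\rangle$ are distinct and $h$ is an isometry, so
\begin{equation}\label{eq:gram}
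s_is_jB(y_i,y_j)=B(x_i,x_j)\neq0\qquad\text{for }i\neq j.
\end{equation}

We claim that at most two isometries $h$ give the same $(x_1,\dots,x_4,y_1,\dots,y_4)$. Indeed, \eqref{eq:gram} determines all products $s_is_j$ with $i\neq j$, and hence $s_1^2=(s_1s_2)(s_1s_3)/(s_2s_3)$. This leaves at most two choices for $(s_1,\dots,s_4)$. Each choice determines the vectors $hx_i$, and so the image $W=\langle hx_1-x_1,\dots,hx_4-x_4\rangle$ of $h-1$. Now $h$ is the identity on $W^\perp=\ker(h-1)$, and $x_1,\dots,x_4$ span a complement of this kernel. So $h$ is determined, which proves the claim.

Eliminating the $s_i$ from \eqref{eq:gram} gives
\[\frac{B(y_1,y_2)B(y_3,y_4)}{B(y_1,y_3)B(y_2,y_4)}=\frac{B(x_1,x_2)B(x_3,x_4)}{B(x_1,x_3)B(x_2,x_4)}.\]
Once $x_1,\dots,x_4,y_1,y_2,y_3$ are given, this says that $B(y_3-\mu y_2,y_4)=0$ for a known scalar $\mu$. As $\langle y_2\rangle\neq\langle y_3\rangle$, the point $\langle y_4\rangle$ lies in a known hyperplane. By Lemma \ref{lem:ovoidbasic}(1),
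\[N\leq2k^7(q^3+1)\lesssim q^{31}K^{-7}.\]

The two bounds give $q\lesssim K^{403}$, which contradicts $K\leq q^{1/500}$ for large $q$.
\end{proof}

\subsection{Partial ovoids in higher rank}

\begin{theorem}\label{thm:ovoids}
There is an absolute constant $C$ such that for all $r\geq3$ and all prime powers $q$, every partial ovoid of $\Q^-(2r+1,q)$ has at most $Cq^{r+1-1/500}$ points.
\end{theorem}

\begin{proof}
Let $\alpha_r$ be the size of a largest partial ovoid $\mathcal O$ of $\Q^-(2r+1,q)$. Proposition \ref{prop:rank3} gives $\alpha_3\lesssim q^{4-1/500}$. For $r\geq4$, the collinearity graph of the quadric has $v$ vertices and degree $\delta$, where
\[v=\frac{q^r-1}{q-1}(q^{r+1}+1),\qquad\delta=\frac{q^r-q}{q-1}(q^r+1).\]
If $Z\notin\mathcal O$ is a point of the quadric, then its neighbours in $\mathcal O$ project injectively from $Z$ to a partial ovoid of $\Q^-(2r-1,q)$. Counting the edges that leave $\mathcal O$ gives $\alpha_r\delta\leq v\alpha_{r-1}$, and hence $\alpha_r\leq q(1+2q^{1-r})\alpha_{r-1}$. The theorem follows, because $\prod_{r\geq4}(1+2q^{1-r})$ is bounded by an absolute constant.
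\end{proof}

\begin{remark}
We have not tried to optimise the constant $1/500$, but it cannot be replaced by a number larger than $1$. If $Q_0$ is an elliptic form on $\Fq^{2r}$ and $U\subseteq\Fq^{2r}$, then the points $\langle(1,-Q_0(u),u)\rangle$, $u\in U$, form a partial ovoid of $\Q^-(2r+1,q)$ exactly when $Q_0(u-u')\neq0$ for all distinct $u,u'\in U$. Let $q\equiv3\pmod 8$ be prime. The form $Q_0=u_1^2+\dots+u_{2r-1}^2+bu_{2r}^2$ is elliptic if we take $b=1$ for odd $r$ and $b=2$ for even $r$. Let $U$ be the box of integer vectors with $0\leq u_i<\sqrt{q/(2r+1)}$. Then $0<Q_0(u-u')<q$ over the integers for distinct $u,u'\in U$, so we obtain a partial ovoid with at least $(q/(2r+1))^r$ points.
\end{remark}

\end{document}
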